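# WILD REDUCTION OF DOUBLE HURWITZ COVERS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. The covers counted by a double Hurwitz number of degree $d$ can have wild reduction at primes $p\le d$. We determine how wild they are, for every prime, degree and genus. When the branch points are general, each cover has the $p$-adic radius of convergence of a $p^a$-th root, for an integer $a$. This integer is distributed over the covers exactly as the largest $p$-adic valuation of an edge weight is distributed over the monodromy graphs of Cavalieri, Johnson and Markwig. For arbitrary branch points, the same graphs give a sharp majorization inequality. The resulting counts are piecewise polynomial, with walls among the translates of the resonance hyperplanes by multiples of $p^a$.

The main tool is a maximum principle for the differential $df/f$, applied once in mixed characteristic and once in characteristic $p$.

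## 1. Introduction

### 1.1. Statement of Results.

Fix a genus $g$ and a tuple $\mathbf x=(x_1,\dots,x_n)$ of nonzero integers with sum zero. Let $d$ be the sum of the positive entries, and assume $r=2g-2+n\ge 1$. Let $b=(b_1,\dots,b_r)$ be a tuple of distinct nonzero elements of an algebraically closed field of characteristic zero.

A *cover branched over $b$* consists of a smooth connected projective curve $C$ of genus $g$, distinct points $P_1,\dots,P_n$, and a function $f$ with divisor $\sum x_iP_i$ whose finite nonzero critical values are the $b_j$. The differential
$$\omega=df/f$$
then has $r$ simple zeros $Q_j$, with $f(Q_j)=b_j$. We always count covers with weight $1/|\mathrm{Aut} f|$. The choice $\mathbf x=(1,\dots,1,-1,\dots,-1)$ gives the classical simply branched covers, with two fibers labeled.

The number of covers is the double Hurwitz number. In [CJM], its chamber structure is derived from the formula
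$$H_g(\mathbf x)=\sum_\Gamma \frac{\varphi_\Gamma}{|\mathrm{Aut}\,\Gamma|}\tag{1}$$
of [CJM10]. Here $\Gamma$ runs over monodromy graphs, and $\varphi_\Gamma$ is the product of the weights of the internal edges. We show that these weights also govern the arithmetic of the covers themselves.

Let $p$ be any prime, and let $K$ be a complete algebraically closed extension of $\mathbb Q_p$, with $v(p)=1$ and $|c|=p^{-v(c)}$. A nonzero element $t$ of a larger such field is *generic* if $|t-c|=\max(|t|,|c|)$ for all $c\in K$.

**Definition 1.1.** For a cover $f$ over $K$ and a generic $t$, let $R(f,t)$ be the largest $R\le1$ such that all $d$ branches of $f^{-1}$ at $t$ are analytic on the disc $|z-t|<R|t|$. Put
$$\rho(f,t)=-\log_pR(f,t),\qquad \rho(f)=\sup_t\rho(f,t).$$

Thus $\rho(f)$ measures how fast powers of $p$ accumulate in the denominators of the algebraic function $f^{-1}$. For the map $z\mapsto z^{p^a}$ its value is
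$$\rho_0=0,\qquad \rho_a=a+\frac1{p-1}\quad(a\ge1).$$

Our first two theorems concern *general* branch points (Definition 3.3). These include every $b$ whose entries have distinct absolute values. They also include every tuple of units whose reduction avoids a certain hypersurface defined over $\mathbb F_p$.

**Theorem 1.2.** *Let $b$ be general. For every cover $f$ branched over $b$ there is an integer $a\ge0$, its* depth*, such that $\rho(f)=\rho_a$. The depth is the largest valuation of $df/f$ on the skeleton of $(C,P_1,\dots,P_n)$. On each component where this valuation is attained, $f$ reduces to a map of inseparable degree exactly $p^a$.*

For a monodromy graph $\Gamma$, let $a(\Gamma)$ be the largest $p$-adic valuation of the weight of an edge, ends included. Our main result counts the covers of each depth.

**Theorem 1.3.** *For general $b$ and every $a\ge0$, the number of covers of depth $a$ branched over $b$ is*
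$$\sum_{\Gamma:\ a(\Gamma)=a}\frac{\varphi_\Gamma}{|\mathrm{Aut}\,\Gamma|}.$$

For special branch points the depth need not be an integer (Example 2.1). An inequality survives, with no hypothesis on $b$.

**Theorem 1.4.** *For every tuple $b$ of distinct elements of $K^*$ and every convex nondecreasing function $\Phi:\mathbb R\to\mathbb R$,*
$$\sum_f\frac{\Phi(\rho(f))}{|\mathrm{Aut} f|}\ \le\ \sum_\Gamma\frac{\varphi_\Gamma}{|\mathrm{Aut}\,\Gamma|}\,\Phi(\rho_{a(\Gamma)}),$$
*where $f$ runs over the covers branched over $b$. Equality holds for general $b$.*

In other words, the concave polygon with slopes $\rho(f)$ lies on or below a combinatorial polygon, and agrees with it generically.

Finally, let $H_g^{[N]}(\mathbf x)$ be the part of (1) coming from graphs with no weight divisible by $N$. By Theorem 1.3, $H_g^{[p^a]}(\mathbf x)$ counts the covers of depth less than $a$. Write $x_I=\sum_{i\in I}x_i$.

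**Theorem 1.5.** *The function $H_g^{[N]}(\mathbf x)$ is a polynomial in $(\mathbf x,N)$ on each chamber of the arrangement*
$$x_I=kN,\qquad k\in\mathbb Z,\quad \emptyset\ne I\subsetneq\{1,\dots,n\},$$
*in the half space $N>0$. On each chamber, $H_g-H_g^{[N]}$ is a polynomial divisible by $N$, of degree at most $4g-4+n$.*

These theorems concern the wildest components of a cover. We do not describe the remaining components of its stable model.

### 1.2. Overview of Methods.

The valuation of $\omega$ is a piecewise linear function $\delta$ on the skeleton. At a maximum of $\delta$, the reduction of $\omega$ has a pole in every direction of the skeleton. A degree count then shows that it has either a simple pole or at least two zeros. Two zeros give two critical values of the same absolute value, so a simple pole occurs whenever the $|b_j|$ are distinct.

When some of the $|b_j|$ agree, we apply the same argument in characteristic $p$. It shows that, for general $b$, no power of the Cartier operator kills the reduction of $\omega$. Local computations then prove Theorem 1.2.

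The depth is therefore an integer, and it varies continuously. Since the general branch points form a connected subset of a Berkovich space, the number of covers of each depth is constant. We compute it near a maximally degenerate configuration, where the monodromy graphs appear.

### 1.3. Connections with earlier work.

For $p>d$, Fulton [Ful69] showed that the Hurwitz scheme is finite étale over the space of branch divisors in characteristic $p$. For smaller primes, Raynaud [Ray99] and Wewers [Wew03] describe stable reduction when $p$ divides the order of the monodromy group exactly once. Their theory underlies the counts of Bouw and Wewers [BW04], and those of Bouw and Osserman [BO11] for four-point covers of degree $p$. Obus [Obu12] treats cyclic Sylow subgroups. The Sylow $p$-subgroup of $S_d$ is noncyclic once $d\ge2p$, and our argument does not use the Galois closure.

Where $f$ has nonconstant reduction, $\delta$ is the different function of Cohen, Temkin and Trushin [CTT16]. Its slope formula appears in [BT20], and related level functions are studied in [BCGGM18] and [TT22]. The distinction between logarithmic and exact reductions is familiar in degree $p$ [Wew03, BT20]. For logarithmic models of Hurwitz spaces with wild ramification, see [Hip26].

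Radii of convergence of algebraic functions control the denominators in Eisenstein's theorem. Dwork and Robba [DR79] proved the bound $\rho(f)\le\log_pd+1/(p-1)$. Corollary 5.4 shows that in large genus almost all covers attain it, with $\log_p d$ rounded down. The upper bound in Section 4 is the computation behind the $p$-adic Rolle theorem [Rob00].

Cavalieri, Johnson and Markwig point out in [CJM, §1.4] that the compactified Jacobians of Oda and Seshadri involve all integer translates of their flow arrangements. Theorem 1.5 gives a periodic arrangement a role in Hurwitz theory, with $\mathbf x/p^a$ as the parameter.

### 1.4. Organization.

Section 2 works through an example and proves the maximum principle. Sections 3 and 4 prove Theorem 1.2. Theorems 1.3, 1.4 and 1.5 are proved in Sections 5, 6 and 7.

## 2. Monodromy Graphs and Skeleta

### 2.1. Monodromy graphs.

A *monodromy graph* is a connected trivalent graph of genus $g$ with $n$ labeled ends, together with a total order on its $r$ internal vertices and positive integer weights on its edges. Internal edges point from earlier vertices to later ones. The $i$-th end has weight $|x_i|$, and is incoming if $x_i>0$ and outgoing otherwise. At every vertex, the incoming and outgoing weights have the same sum.

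Take a complex cover with $|b_1|<\dots<|b_r|$. Its monodromies along circles about $0$ are permutations $\sigma_j=\tau_j\cdots\tau_1\sigma_0$, where the $\tau_j$ are transpositions. Recording how cycles are cut and joined produces a monodromy graph, whose weights are the cycle lengths of $\sigma_0,\dots,\sigma_r$. By [CJM10, §4], the number of covers producing $\Gamma$ is $\varphi_\Gamma/|\mathrm{Aut}\,\Gamma|$.

Thus $H_g^{[N]}$ counts the factorizations in which no $\sigma_j$ has a cycle of length divisible by $N$.

### 2.2. A motivating example.

**Example 2.1.** Let $p$ be odd, $g=0$ and $\mathbf x=(p+1,1,-1,-p-1)$. For $e=v(\epsilon)>0$, consider
$$f=\frac{z^{p+1}(1+\epsilon z)}{z-\epsilon},\qquad \omega=\Big(p+\frac{\epsilon z}{1+\epsilon z}-\frac{\epsilon}{z-\epsilon}\Big)\frac{dz}z .$$
On the circle $v(z)=s$, with $|s|<e$, the coefficient of $dz/z$ has generic valuation
$$\delta(s)=\min(1,\ e-|s|).$$

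If $e>1$, the graph of $\delta$ has a plateau of height $1$. The critical points lie at its two corners, and the critical values have different absolute values.

If $e<1$, the graph has a peak of height $e$, which is not an integer. At the peak $f$ reduces to $z^p$, and $\omega/\epsilon$ reduces to the exact form $d(z+1/z)$. The critical values then reduce to $1$ and $-1$. So a fractional depth forces a relation between the branch points.

There are two monodromy graphs, with internal weights $p+2$ and $p$. Theorem 1.3 says that for general $b$ there are $p+2$ covers of depth zero and $p$ covers of depth one.

### 2.3. Skeleta: formalities.

Let $F$ be an algebraically closed field of any characteristic, complete for a nontrivial real valuation. Let $(C,P_1,\dots,P_n)$ be a smooth pointed curve over $F$, with $n\ge2$. We recall some consequences of semistable reduction; see [BPR13], and [BT20, Lemma 3.3.2] for (2) below.

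The minimal skeleton $\Sigma\subset C^{\rm an}$ is a connected metric graph, with an infinite leg for each $P_i$. The rest of the punctured curve is a disjoint union of open unit discs. A point $y\in\Sigma$ of type 2 corresponds to a component of a semistable model. It determines a valuation $v_y$ on $F(C)$ and a residue curve $C_y$, of genus $g_y$. The closed points of $C_y$ correspond to the directions $e$ of $\Sigma$ at $y$ and to the discs attached at $y$. There is at least one direction at $y$, and there are at least two if $g_y=0$.

Let $f$ be a function whose zeros and poles are among the $P_i$. After scaling so that $v_y(f)=0$, it has a reduction $\bar f$ on $C_y$. The zeros and poles of $\bar f$ occur only at directions of $\Sigma$. On a disc attached at $y$, all values of $f$ reduce to the corresponding value of $\bar f$.

Let $\omega$ be a differential whose poles are exactly the $P_i$. Choose a function $z$ with $v_y(z)=0$ and $d\bar z\ne0$, and put
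$$\delta(y)=v_y(\omega/dz).$$
This is independent of $z$, since $dz$ generates the relative dualizing sheaf at the generic point of the component. Scaling $\omega$ gives a nonzero reduction $\bar\omega_y$ on $C_y$.

The function $\delta$ extends to a continuous piecewise linear function on $\Sigma$, with finitely many breaks, all of type 2. Neither $\Sigma$ nor $\delta$ changes under extension of $F$. The outgoing slopes are
$$\partial_e\delta=\mathrm{ord}_e\,\bar\omega_y+1.\tag{2}$$
The order of $\bar\omega_y$ at any other point is the number of zeros of $\omega$ in the corresponding disc.

Let $s_y$ be the total number of zeros of $\omega$ in discs attached at $y$. Taking the degree of $\bar\omega_y$ gives
$$s_y=2g_y-2+\sum_e(1-\partial_e\delta).\tag{3}$$

Far along the $i$-th leg, the slope of $\delta$ is $\mathrm{ord}_{P_i}\omega+1\le0$. Hence $\delta$ has a maximum. We call a point of type 2 where it is attained a *deepest point*.

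**Lemma 2.2** (Maximum principle). *At a deepest point $y$, the form $\bar\omega_y$ has a pole at every direction of $\Sigma$. Either one of these poles is simple, or $s_y\ge2$. Moreover, if $\omega$ has a zero, then some deepest point has $s_y\ge1$.*

*Proof.* All slopes at $y$ are nonpositive, so (2) gives the poles. If none is simple, all slopes are at most $-1$, and (3) gives
$$s_y\ge2g_y-2+2\,\mathrm{val}(y)\ge2.$$

Now suppose that $s_y=0$ at every deepest point. By (3), each has genus zero, valency two and zero slopes. The set where $\delta$ is maximal is then open and closed, so it is all of $\Sigma$. Hence $\omega$ has no zeros. □

**Definition 2.3.** The *depth* $a(f)$ of a cover over $K$ is the maximum of $\delta$ for $\omega=df/f$.

## 3. Integrality of the Depth

### 3.1. Nilpotent forms.

On a curve over an algebraically closed field of characteristic $p$, the Cartier operator is given in a local parameter by
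$$\mathcal C\Big(\sum c_mz^m\frac{dz}z\Big)=\sum c_{pm}^{1/p}z^m\frac{dz}z.\tag{4}$$
Call a form *nilpotent* if some power of $\mathcal C$ kills it. By (4), a form fails to be nilpotent exactly when, for every $j$, it has a nonzero coefficient $c_m$ with $p^j\mid m$. In particular, a form with a simple pole is not nilpotent. Neither is a nonzero form $du/u$, since $\mathcal C$ fixes it.

**Lemma 3.1.** *Let $F$ be as in Section 2.3, of characteristic $p$. Let $u$ be a nonconstant function on a curve over $F$, and let $\eta$ be a form with a pole at every zero and pole of $u$. Suppose that the zeros of $\eta$ are simple, and that the values of $u$ at these zeros have distinct absolute values. Then $\eta$ is not nilpotent.*

*Proof.* Mark the poles of $\eta$, of which there are at least two, and choose a deepest point $y$. Since $|u|$ takes the same value on all discs attached at $y$, we have $s_y\le1$. By Lemma 2.2, $\bar\eta_y$ has a simple pole, so it is not nilpotent.

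It remains to show that if $\mathcal C\bar\theta_y\ne0$ for a form $\theta$, then $\mathcal C\theta$ is nonzero and has reduction $\mathcal C\bar\theta_y$. Scale $\theta$ to have valuation zero at $y$. With $z$ as in Section 2.3, write
$$\theta=\sum_{i=0}^{p-1}h_i^pz^i\frac{dz}z,\qquad \mathcal C\theta=h_0\frac{dz}z .$$
The elements $1,\bar z,\dots,\bar z^{p-1}$ are linearly independent over the $p$-th powers. Therefore $v_y(h_i)\ge0$ for all $i$, and reducing gives $\mathcal C\bar\theta_y=\bar h_0\,d\bar z/\bar z$. □

### 3.2. General branch points.

For $2\le s\le r$, consider the following data over an algebraically closed field of characteristic $p$:

1. a smooth connected projective curve $D$ of genus at most $g$;
2. a nonconstant function $u$ on $D$ of degree at most $d$;
3. a nonzero nilpotent form $\eta$ whose zeros $q_1,\dots,q_s$ are simple, and which has a pole at every zero and pole of $u$.

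Let $Z_s\subset\mathbb G_m^s$ be the set of tuples $(u(q_1),\dots,u(q_s))$ that arise.

**Lemma 3.2.** *There is a nonzero homogeneous polynomial $\Delta_s\in\mathbb F_p[T_1,\dots,T_s]$ vanishing on $Z_s$.*

*Proof.* The polar divisor $E$ of $\eta$ has degree at most $s+2$. The Cartier operator preserves $H^0(\Omega_D(E))$, which has dimension at most $g+s+1$. So nilpotence is the algebraic condition $\mathcal C^{g+s+1}\eta=0$. The data therefore form a family of finite type over $\mathbb F_p$, and $Z_s$ is constructible by Chevalley's theorem.

Over a field $F$ as in Lemma 3.1, the tuples with distinct absolute values are Zariski dense, and none lies in $Z_s$. Thus $Z_s$ contains no nonempty open set, and its closure is proper. Rescaling $u$ shows that it is invariant under scaling. □

Fix such polynomials, with $\Delta_2$ divisible by $T_1-T_2$. Lift them to homogeneous polynomials over $\mathbb Z$.

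**Definition 3.3.** The tuple $b$ is *general* if, whenever $s\ge2$ entries $b_{j_1},\dots,b_{j_s}$ with $j_1<\dots<j_s$ have the same absolute value $\lambda$,
$$|\Delta_s(b_{j_1},\dots,b_{j_s})|=\lambda^{\deg\Delta_s}.$$

In particular, a general $b$ satisfies $|b_i-b_j|=\max(|b_i|,|b_j|)$ for $i\ne j$. Hence no disc of $C^{\rm an}\setminus\Sigma$ contains two of the $Q_j$.

**Lemma 3.4.** *If $b$ is general and $y$ is a deepest point of a cover branched over $b$, then $\bar\omega_y$ is not nilpotent.*

*Proof.* By Lemma 2.2, we may assume that $s=s_y\ge2$. Scale $f$ so that $v_y(f)=0$. The zeros of $\bar\omega_y$ are simple, and the values of $\bar f$ at them are the reductions of $s$ of the scaled branch points. These reductions are distinct, so $\bar f$ is nonconstant. It has degree at most $d$, and its zeros and poles are poles of $\bar\omega_y$ by Lemma 2.2.

If $\bar\omega_y$ were nilpotent, these $s$ values would form a point of $Z_s$, contrary to Definition 3.3. □

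### 3.3. The inseparable degree.

**Proposition 3.5.** *Let $f$ be a cover over $K$, and let $y\in\Sigma$ be a point of type 2 at which $\bar\omega_y$ is not nilpotent. Then $\delta(y)$ is a nonnegative integer, and $\bar f$ is nonconstant of inseparable degree $p^{\delta(y)}$.*

*Proof.* Scale $f$ so that $v_y(f)=0$. Suppose that $\bar f=\bar u^{p^e}$ for some $e\ge0$. Lifting $\bar u$, we can write $f=u^{p^e}(1+h)$ with $v_y(h)>0$.

Choose a disc attached at $y$ on which $u$ is invertible and $h$ is regular, and let $z$ be a coordinate on it. Expand
$$\omega=\sum_{m\ge1} c_mz^m\frac{dz}z,\qquad \frac{du}u=\sum_{m\ge1} u_mz^m\frac{dz}z,\qquad \log(1+h)=\sum_{m\ge0}\lambda_mz^m.$$
Then $v(c_m)\ge\delta(y)$ and $v(u_m)\ge0$. The valuations $v(\lambda_m)$ are bounded below, because $v_y(h)>0$. Also
$$c_m=p^eu_m+m\lambda_m.\tag{5}$$

By hypothesis, there are indices $m$ with $v(m)$ arbitrarily large and $v(c_m)=\delta(y)$. For one of them $v(m\lambda_m)>\delta(y)$, and (5) gives $e\le\delta(y)$.

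There is therefore a largest possible $e$. So $\bar f$ is nonconstant, and its inseparable degree is $p^e$ for this $e$. Now $d\bar u/\bar u$ is nonzero, hence not nilpotent. We can thus choose $m$ with $v(u_m)=0$ and $v(m\lambda_m)>e$. Then (5) gives $\delta(y)\le v(c_m)=e$. □

## 4. The Radius of Convergence

Together with Lemma 3.4 and Proposition 3.5, the following proves Theorem 1.2.

**Proposition 4.1.** *If $b$ is general and $f$ has depth $a$, then $\rho(f)=\rho_a$.*

*Proof.* Let $t$ be generic and choose $P\in f^{-1}(t)$. Over the extended field, $P$ lies in a disc attached to some $y\in\Sigma$. Take a coordinate $z$ on this disc with $z(P)=0$, and write
$$\psi=f/t-1=\sum_{m\ge1}\psi_mz^m .$$
We have $|\psi|<1$ on the disc, whereas $|b_j/t-1|\ge1$. So the disc contains no $Q_j$, and $d\psi=(1+\psi)\omega$ has no zero there. It follows that
$$v(\psi_m)\ge0,\qquad v(m\psi_m)\ge v(\psi_1)=\delta(y).\tag{6}$$

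**Upper bound.** If $a=0$, then (6) shows that $\psi$ is an automorphism of the open unit disc. Hence $\rho(f)=0$.

Suppose that $a\ge1$. We have $v(m)\le(m-1)/(p-1)$, with equality only for $m=1$ and $m=p$. By (6), the linear term of $\psi$ dominates on the disc $v(z)>1/(p-1)$. So $\psi$ maps this disc isomorphically onto the disc $v(\psi)>\delta(y)+1/(p-1)$. Since $\delta(y)\le a$, we get $\rho(f)\le\rho_a$.

**Lower bound.** Keep $a\ge1$, and let $y$ be a deepest point. After extending the field, choose $P$ reducing to the generic point of $C_y$. Since $\bar f$ is nonconstant, $t=f(P)$ is generic.

The reduction of $d\psi$ is proportional to $\bar f\bar\omega_y$. As $\bar f$ is a $p$-th power,
$$\mathcal C(\bar f\bar\omega_y)=\bar f^{1/p}\,\mathcal C\bar\omega_y\ne0 .$$
This form does not vanish at the generic point. By (4), this means that $v(p\psi_p)=a$.

Consequently the dominant terms of $\psi$ on the circle $v(z)=1/(p-1)$ are $\psi_1z$ and $\psi_pz^p$. So $\psi$ maps the closed disc $v(z)\ge1/(p-1)$ onto the closed disc $v(\psi)\ge\rho_a$ with degree $p$. The cover does not split over the latter disc, and therefore $\rho(f,t)\ge\rho_a$. □

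*Remark* 4.2. By Lemma 2.2, we may take $s_y\ge1$ in this proof. So the supremum defining $\rho(f)$ is attained with $|t|=|b_j|$ for some $j$. If the $b_j$ are units, it is attained on the unit circle.

## 5. Counting Covers by Depth

### 5.1. The depth as a continuous function.

Since $\omega$ vanishes simply at $Q_j$, its derivative there is a nonzero element
$$h_j\in(T^*_{Q_j}C)^{\otimes2}.$$
The stable model of $(C,P_1,\dots,P_n,Q_j)$ defines a lattice in $T^*_{Q_j}C$, and hence a real number $v(h_j)$. This also makes sense when $C$ is nodal.

The lattice comes from the cotangent line bundle on $\overline{\mathcal M}_{g,n+1}$ over $\mathbb Z_p$. A power of this bundle descends to the projective coarse space, where it has a continuous model metric. Thus $v(h_j)$ is continuous on the Berkovich space of any family of stable curves in which $h_j$ is a nowhere vanishing section.

**Lemma 5.1.** *If $b$ is general, then $a(f)=\max_jv(h_j)$.*

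*Proof.* Let $Q_j$ lie in a disc attached at $y_j$, with coordinate $z$ centered at $Q_j$. The lattice is generated by $dz$. Since $Q_j$ is the only zero of $\omega$ in this disc, $v(h_j)=\delta(y_j)$. By Lemma 2.2, some $y_j$ is a deepest point. □

**Example 5.2.** Let $f=z^{x_1}(z-1)^{x_2}$ and $x_3=-x_1-x_2$, ordered so that $v(x_1)=v(x_2)\le v(x_3)$. The critical point is $Q=-x_1/x_3$, and $u=z/Q-1$ is a coordinate on its disc. We compute
$$h=\frac{x_1x_3}{x_2}\,du^2,\qquad v(h)=\max_iv(x_i).$$

### 5.2. Proof of Theorem 1.3.

Let $B\subset\mathbb G_m^r$ be the complement of the diagonals. Let $X$ parametrize covers together with a tangent vector at $Q_1$ on which $h_1$ takes the value $1$. Automorphisms of a cover fix $Q_1$ and act faithfully on its tangent line. So $X$ is a scheme, finite étale over $B$, with a universal family. Each cover gives $2/|\mathrm{Aut} f|$ points of $X$. We take Berkovich spaces over $\mathbb Q_p$.

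**Step 1: the general locus is connected.** Definition 3.3 defines a subset $\mathcal G\subset B^{\rm an}$. It contains all monomial points, that is, all norms
$$\Big|\sum c_\nu b^\nu\Big|=\max_\nu|c_\nu|\lambda^\nu,\qquad\lambda\in\mathbb R_{>0}^r .$$
These form a connected set.

Given a general $b$ and $0\le s\le1$, take the supremum seminorm on the polydisc $|z_j-b_j|\le s|b_j|$. This is a path from $b$ to a monomial point. Along it, the absolute values of the coordinates are constant, and the absolute value of each polynomial is nondecreasing. Definition 3.3 asks that certain absolute values be as large as possible, so the path stays in $\mathcal G$.

**Step 2: the counts are constant.** The function $\max_jv(h_j)$ is continuous on $X^{\rm an}$. Over $\mathcal G$ it equals the depth, and so takes integer values.

Let $\beta\in\mathcal G$ have preimages $\xi_i$. Since $X\to B$ is finite étale, the preimage of a small neighborhood $V$ of $\beta$ is a disjoint union of neighborhoods $V_i$ of the $\xi_i$, each of constant degree over $V$. Shrink $V$ until $\max_jv(h_j)$ varies by less than $1$ on each $V_i$. Every point of $V_i$ over $\mathcal G$ then has the depth of $\xi_i$. So the number of covers of each depth is locally constant on $\mathcal G$, and by Step 1 it is constant.

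**Step 3: evaluation near the boundary.** Put $b_j=t^{-j}$, which is general for $0<|t|<1$. After a base change $t=s^M$, each branch of $X$ near $s=0$ extends to a family of admissible covers in characteristic zero [HM82].

The limiting target is a chain of $r$ lines, each containing one branch point. Over the $j$-th line there is one rational component with three special points, which contains $Q_j$. All other components over this line are power maps. Contracting the latter leaves a curve whose weighted dual graph is a monodromy graph $\Gamma$.

The circles of Section 2.1 are the vanishing cycles of this degeneration. So the number of covers with limit graph $\Gamma$ is $\varphi_\Gamma/|\mathrm{Aut}\,\Gamma|$; see also [CMR16]. These families are defined over $\overline{\mathbb Q}$, and so the same count applies $p$-adically.

The form $\omega$ is the pullback of $dz/z$, which generates the logarithmic dualizing sheaf of the family of targets. It therefore extends over $s=0$, and restricts on each component to the logarithmic differential of the limiting map. In particular, $h_j$ extends without vanishing.

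The stable model of the limiting curve is glued from the stable models of its components. So Example 5.2 computes $v(h_j)$ at $s=0$: it is the largest valuation of the three weights at the $j$-th vertex of $\Gamma$. By continuity, $a(f)$ tends to $a(\Gamma)$ as $s\to0$. Both are integers, so they agree for small $s$. Step 2 completes the proof. □

### 5.3. Two consequences.

**Corollary 5.3.** *Let $d=p^a\ge3$. Up to automorphisms of the source, there are $(2d-2)!\,d^{d-3}/d!$ rational functions of degree $d$ with $2d-2$ given general critical values. Exactly $d^{2d-5}$ of them have depth $a$.*

*Proof.* The total is Hurwitz's formula. In a factorization of the identity into $2d-2$ transpositions, a $d$-cycle can occur as a partial product only at step $d-1$. There are $(d-1)!$ such cycles, and each has $d^{d-2}$ minimal factorizations. Theorem 1.3 gives $(d-1)!\,d^{2d-4}/d!$ covers. □

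For $p=d=3$, the four cubic maps split as $1+3$. This matches the splitting of the four subgroups of order $3$ of an elliptic curve with ordinary reduction. For $p=2$ and $d=4$, the $120$ quartic maps split into $56$ of depth one and $64$ of depth two.

**Corollary 5.4.** *Fix $\mathbf x$ with $d\ge2$, and choose general branch points in each genus. As $g\to\infty$, the proportion of covers of depth $\lfloor\log_pd\rfloor$ tends to $1$.*

*Proof.* Put $N=p^{\lfloor\log_pd\rfloor}$. No weight exceeds $d$, so it suffices to show that almost all factorizations pass through a permutation with an $N$-cycle. Such a permutation can be reached from any other in at most $d$ steps. Hence the proportion of words in $r$ transpositions that never reach one is at most
$$\Big(1-\tbinom d2^{-d}\Big)^{\lfloor r/d\rfloor}.$$
On the other hand, almost all long words are transitive, and their products equidistribute in a coset of $A_d$. So the proportion of words counted by $H_g(\mathbf x)$ stays bounded away from zero. □

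## 6. Arbitrary Branch Points

We prove Theorem 1.4 by expressing the radius through Taylor coefficients, and comparing these with their values at a monomial point.

### 6.1. Taylor coefficients.

Put
$$A_k=\mathbb Q_p\big[b_j^{\pm1},\ t_l^{\pm1},\ (t_l-b_j)^{-1}\big]_{j\le r,\ l\le k}.$$
Note that the differences $b_i-b_j$ are not inverted.

Let $Y\subset X\times\mathbb G_m$ be the locus where $t\ne b_j$ for all $j$. The universal cover restricts to a finite étale map $\mathrm{Spec}\,M\to Y$. The derivation $\partial=\partial/\partial t$ extends uniquely to $M$. Let $M_0$ be the integral closure of $A_1$ in $M$.

**Lemma 6.1.** *The derivation $\partial$ preserves $M_0$.*

*Proof.* Integrality over $A_1$ can be checked at primes of height one. Away from the primes $(b_i-b_j)$, the extension is étale. At $(b_i-b_j)$, Abhyankar's lemma makes it étale after adjoining a root $\pi$ of $b_i-b_j$ and normalizing. The derivation extends with $\partial\pi=0$, and then extends to every étale algebra. □

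Choose generators $\phi_i$ of the $A_1$-module $M_0$. Put $D_m=t^m\partial^m/m!$. Let $\mathcal F_m$ consist of the constant $1$ and the functions
$$\mathrm{tr}_{M/\mathcal O(Y)}(\phi_i\,D_{m'}\phi_j),\qquad m'\le m .$$
These are regular on $Y$, and integral over $A_1$ by Lemma 6.1. Set
$$\gamma_m(f,t)=\max_{G\in\mathcal F_m}|G(f,t)|.$$

The next lemma is a form of the standard description of generic radii by spectral norms [Ked10].

**Lemma 6.2.** *If $t$ is generic, then $\gamma_m(f,t)^{1/m}$ converges to $R(f,t)^{-1}$.*

*Proof.* The $\phi_i$ span the fiber of $M$ at $(f,t)$, and its trace form is nondegenerate. So, up to factors bounded independently of $m$, $\gamma_m$ is the largest absolute value of a Taylor coefficient of order at most $m$ of a branch of some $\phi_j$, in the variable $z/t-1$. The disc $|z-t|<|t|$ avoids the branch points, and the $\phi_j$ generate the algebra of the cover over it. Hence $\limsup\gamma_m^{1/m}=R(f,t)^{-1}$.

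To see that the limit exists, let $L$ be the completion of $K(t)$, and let $E=K(C)\otimes_{K(t)}L$. Give $E$ the norm $\|e\|=\max_i|\mathrm{tr}(\phi_ie)|$. The operators $D_m$ have norm at most $1$ on $L$. By the Leibniz rule, $\gamma_m$ agrees up to bounded factors with $\max_{m'\le m}\|D_{m'}\|$, where these are operator norms on $E$. Now $\|\partial^m\|^{1/m}$ converges by submultiplicativity, and $|m!|^{1/m}$ converges too. Therefore so does $\gamma_m^{1/m}$. □

### 6.2. Proof of Theorem 1.4.

Choose distinct points $f_1,\dots,f_k$ of the fiber $X_b$, and generic elements $t_1,\dots,t_k$ of a common extension of $K$. Put $w=(b,t_1,\dots,t_k)$. Let $w'=(b',t_1',\dots,t_k')$ represent the monomial point with the same absolute values. Then $b'$ is general, and each $t_l'$ is generic over the completed algebraic closure of $\mathbb Q_p(b')$.

Genericity gives $|t_l-b_j|=|t'_l-b'_j|$. Hence
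$$|h(w)|\le|h(w')|\qquad\text{for all }h\in A_k.\tag{7}$$

Consider the scheme of tuples $(f_1,t_1,\dots,f_k,t_k)$ in which the $f_l$ are distinct points of one fiber of $X$. It is finite étale over the complement of the diagonals $b_i=b_j$ in $\mathrm{Spec}\,A_k$. For $G_1,\dots,G_k\in\mathcal F_m$, the function $\prod_lG_l(f_l,t_l)$ on this scheme is integral over $A_k$. Since $A_k$ is normal, its characteristic polynomial has coefficients in $A_k$.

The largest absolute value of a root of $T^e+c_1T^{e-1}+\dots+c_e$ is $\max_i|c_i|^{1/i}$. Applying (7) to the coefficients gives
$$\prod_l\gamma_m(f_l,t_l)\le\max\ \prod_l\gamma_m(f_l',t_l'),$$
where the maximum is over tuples of distinct points $f'_l\in X_{b'}$. Take $m$-th roots, apply Lemma 6.2, and then take the supremum over the $t_l$. We obtain
$$\sum_{l=1}^k\rho(f_l)\le\max\ \sum_{l=1}^k\rho(f_l').$$

Thus, for every $k$, the sum of the $k$ largest values of $\rho$ on $X_b$ is at most the corresponding sum on $X_{b'}$. By the Tomić–Weyl inequality for weak majorization,
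$$\sum_{f\in X_b}\Phi(\rho(f))\le\sum_{f'\in X_{b'}}\Phi(\rho(f'))$$
for every convex nondecreasing $\Phi$. Dividing by two turns both sides into weighted sums over covers. Theorems 1.2 and 1.3 evaluate the right side, and give equality for general $b$. □

## 7. Chambers

**Example 7.1.** In genus one with $\mathbf x=(d,-d)$, a monodromy graph has two parallel internal edges, of weights $i$ and $d-i$. For $kN<d<(k+1)N$,
$$H_1^{[N]}(d,-d)=\frac{d^3-d}{12}-\sum_{j=1}^kjN(d-jN).$$
Crossing the wall $d=kN$ upwards changes the polynomial by $-kN(d-kN)$. So translated walls do occur.

For the general case we use the following standard fact about flow polytopes. Let an acyclic directed graph have vertex set $V$, with $m$ edges and first Betti number $h$. Sum the product of the edge weights over all nonnegative integer flows with prescribed net outflow $y\in\mathbb Z^V$. On each face of the arrangement
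$$\sum_{u\in V'}y_u=0,\qquad V'\subset V,\tag{8}$$
the result is a polynomial in $y$ of degree at most $m+h$. This follows from total unimodularity and polynomiality on closed chambers [BV97]; compare [CJM, §3].

*Proof of Theorem 1.5.* Fix a chamber $\mathfrak c$. On it no $x_i$ is divisible by $N$. Group the terms of (1) by their underlying directed, vertex-ordered graph $G$. By inclusion-exclusion, the contribution of $G$ to $H_g^{[N]}$ is
$$\frac1{|\mathrm{Aut}\,G|}\sum_S(-1)^{|S|}\sum_{(k_e)_{e\in S}}\ \prod_{e\in S}Nk_e\ \sum_w\prod_{e\notin S}w_e .$$
Here $S$ runs over sets of internal edges, and the $k_e$ are positive integers. The innermost sum is over the flows on the remaining internal edges, once $w_e=Nk_e$ has been fixed for $e\in S$. Since weights are at most $d$, and $d/N$ is bounded on $\mathfrak c$, a fixed finite set of tuples $(k_e)$ suffices.

Fix $S$ and $(k_e)$. The remaining flow has a net outflow $y$ that is linear in $(\mathbf x,N)$. For a set $V'$ of internal vertices,
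$$\sum_{u\in V'}y_u=x_I+kN,$$
where $I$ is the set of ends attached to $V'$ and $k$ is a fixed integer. If $I$ is nonempty and proper, this expression has constant sign on $\mathfrak c$. Otherwise it equals $kN$, which has constant sign or vanishes identically. So $y$ stays in one face of (8). The term is therefore a polynomial in $(\mathbf x,N)$, of degree at most $3g-3+n$ plus the first Betti number of $G\setminus S$.

The terms with $S=\emptyset$ add up to $H_g$, and all other terms are divisible by $N$. A separating edge of positive weight has weight $|x_I|$ for a nonempty proper $I$, and this is not a multiple of $N$ on $\mathfrak c$. So in a nonzero term, every edge of $S$ lies on a cycle. If $S\neq\emptyset$, then $G\setminus S$ has first Betti number at most $g-1$, which gives the degree bound. □
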